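\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,a4wide}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\fo}{{\mathfrak o}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\fP}{{\mathfrak P}}
\DeclareMathOperator{\nm}{N}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\vol}{vol}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\begin{document}

\begin{center}
{\LARGE\bf Incommensurable hyperbolic pentagons\\[2mm] with the same spectrum}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
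\end{center}
\vspace*{5mm}

\begin{abstract}
We give two explicit convex hyperbolic pentagons, each with four right angles
and one angle $\pi/4$, whose reflection groups are incommensurable. By comparing
the trace formulae of two quaternion algebras over $\Q(\sqrt{17})$, we prove that
the pentagons have the same Laplace eigenvalues, with multiplicities, for eight
choices of mixed Dirichlet--Neumann boundary conditions. The spectrum of a
hyperbolic drum with mixed conditions therefore determines neither its
commensurability class nor, up to rational multiples, the lengths of its periodic
billiard trajectories. No transplantation relates the two drums. We also obtain
infinitely many pairs of incommensurable closed hyperbolic surfaces carrying
isospectral flat real line bundles.
\end{abstract}

\vspace*{3mm}
\noindent{\small{\bf Key words:} isospectral drums, commensurability, Selberg
trace formula, arithmetic reflection groups\\
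{\bf AMS subject classifications:} 58J53, 11F72, 30F35, 35P05}

\section{Introduction}

The isospectral hyperbolic surfaces constructed by Vign\'eras \cite{Vig2} and
Sunada \cite{Sun} have a finite cover in common, and it is an old question whether
isospectrality forces this. Reid \cite{Reid1} proved that it does for closed
arithmetic surfaces. For general closed surfaces the question is open, see
\cite{Reid2,BS}. In higher rank, Lubotzky, Samuels and Vishne \cite{LSV} found
isospectral locally symmetric spaces that are incommensurable, while Prasad and
Rapinchuk \cite{PR} proved commensurability for many types of arithmetic spaces.

The same question arises for drums, by which we mean compact hyperbolic polygons
with a Dirichlet or a Neumann condition on each side. Isospectral drums, Euclidean
as well as hyperbolic, are produced by the transplantation method of Buser
\cite{Bus1} and B\'erard \cite{Ber}, in which both drums are assembled from mirror
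images of one tile. This gives the plane domains of \cite{GWW,BCDS}, the convex
hyperbolic polygons of \cite{GW}, and the examples with mixed conditions in
\cite{JLNP,LPP}. Herbrich \cite{Her} showed that every transplantable pair comes
from the extension of Sunada's theorem given in \cite{BPB}. If two transplantable
polygons are fundamental domains of reflection groups, then these groups are
commensurable. To our knowledge, no incommensurable isospectral pair has been known
for any choice of boundary conditions.

We show that such pairs exist. Theorem~\ref{thm:iso} states that two explicit
pentagons $P$ and $P'$ are isospectral for eight choices of mixed conditions. In one
of these, each pentagon has the Dirichlet condition on four sides and the Neumann
condition on its fifth. By Theorem~\ref{thm:inc} the pentagons are incommensurable,
although both are arithmetic. In fact, each has infinitely many periodic billiard
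trajectories whose lengths have no rational multiple occurring in the other. It
follows that they have no common tile (Corollary~\ref{cor:tile}).
Theorem~\ref{thm:closed} is a version for closed surfaces with flat line bundles.
Thus the commensurability question has a negative answer for drums with mixed
conditions. We do not settle it for pure Dirichlet or Neumann conditions, or for the
untwisted Laplacian on closed surfaces.

The proof compares two trace formulae class by class, as in the work of Jacquet and
Langlands \cite[\S16]{JL}. For Maa\ss\ forms such a comparison was carried out in
classical terms by Bolte and Johansson \cite{BJ}, with a signed combination of
embedding numbers cancelling the classes that are absent from the division algebra.
The use of this correspondence to relate incommensurable spaces goes back to
\cite{LSV}. In our situation the cancellation comes from a sign character at the
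primes above $2$. It is one of the characters defining the simple supercuspidal
representations of Gross and Reeder \cite{GR}, for which the local correspondence is
known in much greater generality \cite{IT}. We need the exact signs, and give a
short direct proof. The point is that over $\Q_2$ these characters are real, and
that over $\Q(\sqrt{17})$ the groups carrying them are generated by reflections.
The characters then amount to boundary conditions.

Section~\ref{sec2} describes the pentagons and the quaternion algebras. The
calculation over $\Q_2$ and the identification of the reflection groups occupy
Section~\ref{sec3}. The trace formulae are compared in Section~\ref{sec4}, and the
results are deduced in Section~\ref{sec5}.

\section{Background and notations}
\label{sec2}

We write $\cH$ for the hyperbolic plane and identify its full isometry group with
$PGL_2(\R)$. A Coxeter polygon is a compact convex polygon whose angles are
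submultiples of $\pi$. It is a fundamental domain for the discrete group $\Gamma$
generated by the reflections in its sides. Two Coxeter polygons are
\emph{commensurable} if their groups have subgroups of finite index that are
conjugate in $PGL_2(\R)$. The lengths of the periodic billiard trajectories are the
positive translation lengths of the elements of $\Gamma$. Here a trajectory that
hits a corner is continued by unfolding.

For a cocompact discrete group $\Gamma$ and a character $\chi:\Gamma\to\{\pm1\}$, let
$L^2(\Gamma,\chi)$ be the space of locally square integrable functions on $\cH$ with
$\psi(\gamma z)=\chi(\gamma)\psi(z)$. Boundary conditions on a polygon will be encoded
by signs, $+1$ for Neumann and $-1$ for Dirichlet. The associated Laplacian is
defined by the form $\int|\nabla\psi|^2$ on the $H^1$-functions that vanish on the
sides of sign $-1$. Suppose that the polygon is a Coxeter polygon with group
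$\Gamma$, and that the signs are the values of $\chi$ on the reflections in its sides.
The equivariant extension of an $H^1$-function on the polygon is locally $H^1$
exactly when the function vanishes on the sides of sign $-1$. Hence restriction
identifies the Laplacian on $L^2(\Gamma,\chi)$ with that of the boundary problem.

Put
\[
\omega=\frac{1+\sqrt{17}}2,\qquad u=\omega+1,\qquad v=\omega-2,
\]
so that $\omega(\omega-1)=4$, $uv=2$ and $u-v=3$. We define positive numbers
$a,b,c,d$ by
\[
\cosh^2a=\frac{\omega+2}4,\quad\cosh^2b=\frac{\omega+3}4,\quad
\cosh^2c=\frac{\omega+2}2,\quad\cosh^2d=\omega+2 .
\]
Approximately, $a=0.366$, $b=0.590$, $c=0.972$ and $d=1.392$.

Consider a quadrilateral with three right angles, and call the two sides not
containing the fourth vertex its legs. Such a quadrilateral with legs $\ell,\ell'$
and fourth angle $\pi/4$ exists if and only if $2\sinh^2\ell\,\sinh^2\ell'=1$. The
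side opposite to the leg $\ell$ then has length $\ell^*$, where
$\cosh^2\ell^*=2\cosh^2\ell$, see \cite[\S2.3]{Bus2}. The pairs $(b,c)$ and $(a,d)$
satisfy the condition, and the triplication formula gives $b^*=3a$, $c^*=d$,
$a^*=c$, $d^*=3b$. We obtain two quadrilaterals of area $\pi/4$, whose sides we
number as follows.
\begin{itemize}
\item $Q$ has sides $1,3,2,4$ in cyclic order, of lengths $3a,c,b,d$. The acute
angle lies between sides $4$ and $1$.
\item $Q'$ has sides $2,1,4,3$ in cyclic order, of lengths $3b,a,d,c$. The acute
angle lies between sides $3$ and $2$.
\end{itemize}
Let $r_m$ and $r'_m$ be the reflections in side $m$ of $Q$ and $Q'$, and let $W$ and
$W'$ be the groups that they generate. Our drums are
\[
P=Q\cup r_3Q\cup r_4Q,\qquad P'=Q'\cup r'_4Q'\cup r'_2Q' .
\]
Each is a convex pentagon of area $3\pi/4$ with four right angles and one angle
$\pi/4$. Choose signs $\sigma_1,\dots,\sigma_4$ with
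\begin{equation}
\label{eq:signs}
\sigma_1\sigma_2\sigma_3\sigma_4=1 .
\end{equation}
The following tables list the sides in cyclic order, starting at the acute vertex,
together with the boundary conditions that we impose.
\begin{equation}
\label{eq:tables}
\begin{array}{ll|ccccc}
P:&\text{length}&6a&3a&c&3b&d\\
&\text{reflection}&r_1&r_4r_1r_4&r_4r_3r_4&r_2&r_3r_4r_3\\
&\text{sign}&\sigma_1&-\sigma_1&\sigma_3&\sigma_2&\sigma_4\\[3mm]
P':&\text{length}&2c&c&d&3a&3b\\
&\text{reflection}&r'_3&r'_2r'_3r'_2&r'_2r'_4r'_2&r'_1&r'_4r'_2r'_4\\
&\text{sign}&\sigma_3&-\sigma_3&\sigma_4&\sigma_1&\sigma_2
\end{array}
\end{equation}
The reflection groups of $P$ and $P'$ are denoted by $\Gamma$ and $\Gamma'$. They
have index $3$ in $W$ and $W'$.

We turn to the arithmetic, for which \cite{Vig1} is a general reference. Let
$F=\Q(\sqrt{17})\subset\R$, with ring of integers $\fo=\Z[\omega]$ and adele ring
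$\A$. The given real place is $\infty_1$ and the other one is $\infty_2$. The class
number is one and the fundamental unit $4+\sqrt{17}$ has norm $-1$, so the narrow
class number is one as well. Moreover $\zeta_F(-1)=\frac13$. The prime $2$ splits
into $\fp=(v)$ and $\fq=(u)$, and both completions are $\Q_2$. From $v^2+3v=2$ and
$u^2-3u=2$ one finds that $v\equiv2\pmod 8$ at $\fp$ and $u\equiv6\pmod 8$ at $\fq$.
This gives the following classes in $\Q_2^\times/\Q_2^{\times2}$, where ``odd''
stands for odd valuation.
\begin{equation}
\label{eq:classes}
\begin{array}{c|cccc}
&\omega-1&u&v&2\omega\\ \hline
\text{at }\fp&3&5&\text{odd}&\text{odd}\\
\text{at }\fq&5&\text{odd}&3&\text{odd}
\end{array}
\end{equation}
These four numbers are positive at $\infty_1$, negative at $\infty_2$, and units at
all odd primes. We consider the quaternion algebras
\[
B=\Bigl(\frac{u,\;v}{F}\Bigr),\qquad B'=\Bigl(\frac{2\omega,\;\omega-1}{F}\Bigr),
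\]
with standard bases $1,i,j,k$ and $1,i',j',k'$. Both are split at $\infty_1$ and at
the odd primes, and both are ramified at $\infty_2$. Since $\Q_2(\sqrt5)$ is
unramified, (\ref{eq:classes}) shows that $B$ is ramified at $\fp$ and $B'$ at $\fq$.
The number of ramified places is even, so
\begin{equation}
\label{eq:ram}
\operatorname{Ram}B=\{\infty_2,\fp\},\qquad
\operatorname{Ram}B'=\{\infty_2,\fq\}.
\end{equation}
We write $\tr$ and $\nm$ for the reduced trace and norm, and $G$, $G'$ for the
algebraic groups $B^\times/F^\times$, $B'^\times/F^\times$. The place $\infty_1$
embeds $G(F)$ and $G'(F)$ into $PGL_2(\R)$.

Let $\cO$ be an Eichler order of level $\fq$ in $B$, or of level $\fp$ in $B'$, and let
$\cO^1$ be its group of units of norm one. The volume formula \cite[Ch.~IV]{Vig1}
gives
\begin{equation}
\label{eq:area}
\operatorname{area}(\cO^1\backslash\cH)=2\pi\,\zeta_F(-1)\,(2-1)(2+1)=2\pi .
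\end{equation}

\section{Auxiliary results}
\label{sec3}

We begin over $\Q_2$. Let $A$ be either $M=M_2(\Q_2)$ or the quaternion division
algebra $D$, and put $\kappa=1$ or $\kappa=-1$, respectively. In $M$ we take
\[
\Lambda=\begin{pmatrix}\Z_2&\Z_2\\2\Z_2&\Z_2\end{pmatrix},\qquad
\Pi=\begin{pmatrix}0&1\\2&0\end{pmatrix}.
\]
In $D$ we take for $\Lambda$ the maximal order and for $\Pi$ any element with $\Pi^2=2$.
In both cases $\tr\Pi=0$, the radical of $\Lambda$ is $\fP=\Pi\Lambda=\Lambda\Pi$, and
$\tr\fP\subset2\Z_2$. Note that $\Z_2^\times\subset1+\fP$.

Let $H=A^\times/\Q_2^\times$, and let $J$ be the image in $H$ of
$\langle\Pi\rangle(1+\fP)$. If $A=M$, then $\Lambda^\times=1+\fP$. So $J$ is the
stabiliser of an edge of the Bruhat--Tits tree, which is $3$-regular, and $H/J$ is
the set of all edges. If $A=D$, then $H$ modulo the image of $1+\fP$ is
$\F_4^\times\rtimes\Z/2\cong S_3$, and $J$ is the preimage of a subgroup of order
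two. In this case $H/J$ has three elements, and each of the three conjugates of $J$
arises from some choice of $\Pi$.

For $\theta\in\{\pm1\}$ we set
\begin{equation}
\label{eq:char}
\chi_\theta\bigl(\Pi^m(1+x)\bigr)=(\kappa\theta)^m\,(-1)^{\tr(\Pi^{-1}x)},\qquad x\in\fP .
\end{equation}
On $1+\fP$ this is multiplicative, because $\tr\fP\subset2\Z_2$. It is invariant under
conjugation by $\Pi$, and trivial on $\Pi^2$ and on $\Z_2^\times$. So $\chi_\theta$ is a
character of $J$. Let $f_\theta$ be its extension by zero to $H$.

\begin{lemma}
\label{lem:local}
Let $\gamma\in A^\times$ generate a separable quadratic algebra $E$, and let
$T=E^\times/\Q_2^\times$.
\begin{enumerate}
\item[\rm(i)] If $E$ is a field, put
$S_A(\gamma)=\sum_{g\in H/J}f_\theta(g^{-1}\gamma g)$. Then
$S_M(\gamma_1)=-S_D(\gamma_2)$ whenever $\gamma_1$ and $\gamma_2$ have the same
characteristic polynomial.
\item[\rm(ii)] If $E$ is split, then
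$\int_{T\backslash H}f_\theta(g^{-1}\gamma g)\,dg=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We scale $\gamma$ so that $\nm(\gamma)$ has valuation $0$ or $1$. A conjugate of
$\gamma$ then has its class in $J$ if and only if it lies in $1+\fP$ or in
$\Pi(1+\fP)$, respectively. Both sets have traces in $2\Z_2$. We may therefore assume
that $\tr\gamma\in2\Z_2$, since otherwise all terms vanish. If $\nm(\gamma)$ is a
unit, we put $x=\gamma-1$, so that $\tr x$ and $\nm(x)$ lie in $2\Z_2$. There are three
cases.

\emph{Case 1: $\nm(\gamma)$ has valuation $1$.} The characteristic polynomial is
Eisenstein, so $E$ is a ramified field. The element $\gamma$ fixes exactly one point
of $H/J$. Indeed, for $A=D$ it acts as a transposition. For $A=M$ it stabilises the
edge given by the chain of ideals of $\Z_2[\gamma]$. It inverts this edge, because it
changes the parity of the vertices, and so it stabilises no other. For
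$y=\Pi(1+z)$ we have $\tr y=2\tr(\Pi^{-1}z)$. Hence
\[
S_A(\gamma)=\kappa\,\theta\,(-1)^{\tr(\gamma)/2}.
\]

\emph{Case 2: $\nm(\gamma)$ is a unit and $\nm(x)$ has valuation $1$.} Again $E$ is a
field. A conjugate of $x$ lies in $\fP$ if and only if it lies in $\Pi\Lambda^\times$.
For $A=M$, Case 1 applied to $x$ shows that exactly one edge contributes. Its
contribution is $+1$, since $\Lambda^\times=1+\fP$ has even traces. For $A=D$, the cosets
in $H/J$ are represented by the cube roots of unity $t$ in a subfield of $D$, and
\[
\Pi^{-1}t^{-1}xt\equiv t^{-1}\,\Pi^{-1}x\pmod\fP .
\]
This runs through $\F_4^\times$, whose traces to $\F_2$ are $0,1,1$. The three terms
are $+1,-1,-1$. Thus $S_M=1$ and $S_D=-1$.

\emph{Case 3: $\nm(\gamma)$ is a unit and $\nm(x)\in4\Z_2$.} Now $y=x/2$ is integral
over $\Z_2$. For $A=D$ all conjugates of $x$ lie in $2\Lambda=\fP^2$, so each of the
three terms is $+1$ and $S_D=3$.

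For $A=M$, let $\cS$ be the subtree spanned by the classes of the lattices $L$ with
$yL\subset L$. It is not empty. Consider the standard edge, with end points
$\Z_2\oplus\Z_2$ and $\Z_2\oplus2\Z_2$. If one of them lies in $\cS$, then $x\in\fP$.
Conversely, let $x\in\fP$, and write
\[
x=\begin{pmatrix}2\alpha&\beta\\2\delta&2\varepsilon\end{pmatrix},\qquad
\alpha,\beta,\delta,\varepsilon\in\Z_2 .
\]
The first end point lies in $\cS$ if and only if $\beta$ is even, and the second if and
only if $\delta$ is even. As $\nm(x)\in4\Z_2$, at least one of these holds. Moreover
$\tr(\Pi^{-1}x)=\beta+\delta$. After conjugation this applies to every edge. So the
edges of $\cS$ contribute $+1$, the edges with exactly one end point in $\cS$
contribute $-1$, and all others contribute $0$.

If $E$ is a field, then $\cS$ is a finite tree, with $n_0$ vertices and $n_1=n_0-1$
edges, say. There are $3n_0-2n_1$ edges leaving it, and so
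\[
S_M=n_1-(3n_0-2n_1)=3(n_1-n_0)=-3 .
\]
This proves (i). If $E$ is split, choose $\tau\in T$ that translates the axis of $T$.
The group $\langle\tau\rangle$ is cocompact in $T$ and acts freely on the tree, and the
integral in (ii) is a multiple of the same sum taken over the edges modulo
$\langle\tau\rangle$. The quotient $\langle\tau\rangle\backslash\cS$ is a finite
connected graph with fundamental group $\Z$. It has $n_1=n_0$, and the sum vanishes.
\end{proof}

The boundary conditions will be read off from the values of $\chi_\theta$ on
involutions.

\begin{lemma}
\label{lem:inv}
Let $x\in A^\times$ have trace zero, and suppose that its class lies in $J$.
\begin{enumerate}
\item[\rm(i)] If $x^2$ has odd valuation, then $\chi_\theta(x)=\kappa\theta$.
\item[\rm(ii)] If $x^2\in5\,\Q_2^{\times2}$, then $\chi_\theta(x)=-\kappa$.
\item[\rm(iii)] Let $x^2\in3\,\Q_2^{\times2}$. If $A=M$, then $\chi_\theta(x)=1$. If
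$A=D$, then the three values $f_\theta(g^{-1}xg)$, $g\in H/J$, are $+1,-1,-1$ in some
order.
\end{enumerate}
\end{lemma}

\begin{proof}
We apply the preceding proof to $x$ in place of $\gamma$. Part (i) is Case 1. In the
other parts we may assume that $x^2=5$ or $x^2=3$, and we have $\nm(x-1)=1-x^2$. So
(iii) is Case 2 and (ii) falls under Case 3. In (ii), the element $y=(x-1)/2$
satisfies $y^2+y-1=0$. This polynomial is irreducible modulo $2$, so for $A=M$ the
tree $\cS$ has no edge, and every contribution is $-1$.
\end{proof}

We now return to the global algebras.

\begin{lemma}
\label{lem:W}
For suitable identifications at $\infty_1$, the group $W$ is the normaliser in $G(F)$
of an Eichler order of level $\fq$, and $W'$ is the normaliser in $G'(F)$ of an Eichler
order of level $\fp$. For $m=1,2,3,4$, the reflections $r_m$ and $r'_m$ are
represented by pure quaternions with square $\omega-1$, $u$, $v$, $2\omega$,
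respectively.
\end{lemma}

\begin{proof}
At $\infty_1$, the pure quaternions with the form
$\langle x,y\rangle=\frac12\tr(xy)$ have signature $(2,1)$. An element with $x^2>0$
acts on $\cH$ as the reflection with normal vector $x$. We take
\[
\begin{array}{llll}
x_1=i+k,&x_2=-i,&x_3=-j,&x_4=uj+k,\\[1mm]
x'_1=-j',\quad&x'_2=\frac14(ui'+k'),\quad&x'_3=\frac12(\omega j'+k'),\quad&x'_4=-i' .
\end{array}
\]
Using $k^2=-2$ and $k'^2=-8$, one finds the Gram matrices
\[
\begin{pmatrix}\omega-1&-u&0&-2\\-u&u&0&0\\0&0&v&-2\\-2&0&-2&2\omega\end{pmatrix},
\qquad
\begin{pmatrix}\omega-1&0&-2&0\\0&u&-1&-u\omega/2\\-2&-1&v&0\\0&-u\omega/2&0&2\omega
\end{pmatrix}.
\]
For $m<n$, the non-zero values of
\[
c_{mn}=\frac{4\langle x_m,x_n\rangle^2}{x_m^2\,x_n^2}
=\frac{\tr(x_mx_n)^2}{\nm(x_mx_n)}
\]
and of the corresponding numbers $c'_{mn}$ are
\begin{equation}
\label{eq:cmn}
\begin{array}{lll}
c_{14}=2,\quad&c_{12}=2\omega+4=4\cosh^2c,\quad&c_{34}=\omega+3=4\cosh^2b,\\[1mm]
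c'_{23}=2,&c'_{13}=4\omega+8=4\cosh^2d,&c'_{24}=\omega+2=4\cosh^2a .
\end{array}
\end{equation}
After normalisation, the Gram matrices are therefore those of the outer normals of
$Q$ and $Q'$. We may thus identify $r_m$ with $x_m$ and $r'_m$ with $x'_m$.

The rest of the argument is the same for both groups, and we give it for $W$. Let $w$
be a finite place at which $B$ splits. The numbers (\ref{eq:cmn}) are integral, so all
$r_m$ and $r_mr_n$ have a fixed point in the barycentric subdivision of the tree at
$w$. By \cite[I.6.5]{Ser}, the whole group $W$ has a fixed point. If $w$ is odd, the
$\nm(x_m)$ are units, so $W$ preserves the parity of vertices and fixes a vertex. For
almost all $w$ we can take the vertex given by a fixed maximal order of $B$. At $\fq$,
the norm of $x_4$ has odd valuation, so the fixed point is the midpoint of an edge.
These vertices, this edge and the maximal order at $\fp$ define an Eichler order $\cO$
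of level $\fq$, which is normalised by $W$.

Let $\widetilde W\supset W$ be its normaliser in $G(F)$. The reduced norm maps
$\widetilde W$ to $F^\times/F^{\times2}$ with kernel $\cO^1/\{\pm1\}$. The image
consists of classes that are positive at $\infty_2$ and have even valuation at all odd
primes. There are eight such classes. By (\ref{eq:area}), the group $\widetilde W$ has
covolume at least $\pi/4$. This is the area of $Q$, so $\widetilde W=W$.
\end{proof}

Define a compact open subgroup $K=\prod_wK_w$ of the finite adelic points of $G$ as
follows. At an odd prime, $K_w$ is the image of $\cO_w^\times$. At $\fq$ it is the
normaliser of $\cO_\fq$, which we identify with $J\subset PGL_2(\Q_2)$. At $\fp$ it is
one of the three conjugates of $J$, to be chosen in the next lemma. The group $K'$ is
defined in the same way, with $\fp$ and $\fq$ interchanged.

Given signs as in (\ref{eq:signs}), we put
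\begin{equation}
\label{eq:theta}
\theta_\infty=\sigma_1,\qquad\theta_\fp=-\sigma_1\sigma_3,\qquad
\theta_\fq=\sigma_1\sigma_2 .
\end{equation}
Let $\chi_\infty$ be the character of $PGL_2(\R)$ that is trivial on the orientation
preserving elements and equals $\theta_\infty$ on the others. On $K_\fp$ and $K'_\fp$ we
take the character (\ref{eq:char}) with $\theta=\theta_\fp$, and on $K_\fq$ and $K'_\fq$
the one with $\theta=\theta_\fq$. We call these $\chi_\fp$ and $\chi_\fq$. The product
$\chi_\infty\chi_\fp\chi_\fq$ is a character $\chi$ of $G(F)\cap K$, and likewise a
character $\chi'$ of $G'(F)\cap K'$.

\begin{lemma}
\label{lem:Gamma}
One can choose $K_\fp$ and $K'_\fq$ such that $G(F)\cap K=\Gamma$ and
$G'(F)\cap K'=\Gamma'$. The values of $\chi$ and $\chi'$ on the reflections in the sides
of $P$ and $P'$ are then the signs in {\rm(\ref{eq:tables})}.
\end{lemma}

\begin{proof}
Consider the map $W\to G(F_\fp)\to S_3$. By (\ref{eq:classes}), the involutions $r_1$
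and $r_2$ map into the subgroup of order three, hence to the identity, while $r_3$ and
$r_4$ map to transpositions. These transpositions are distinct. Otherwise $x_3x_4$
would lie in $\Q_2^\times(1+\fP)$ and $c_{34}$ would be even, whereas $\omega+3$ is a
unit at $\fp$. Let $K_\fp$ be the stabiliser of the point that is moved by both
transpositions. Then $1,r_3,r_4$ represent the three cosets of $K_\fp$, and $G(F)\cap K$
has index $3$ in $W$. It contains the five reflections listed in (\ref{eq:tables}),
and so it equals $\Gamma$. For $W'$ the argument is the same, with the transpositions
$r'_2$, $r'_4$ and the unit $c'_{24}=\omega+2$ at $\fq$.

Almost all local values follow at once from (\ref{eq:classes}) and
Lemma~\ref{lem:inv}. The exceptions are those covered by part (iii) for $A=D$. The
three values of that part for $r_1$ at $\fp$ are taken at $r_1$, $r_3r_1r_3$ and
$r_4r_1r_4$. The first two elements are equal, since sides $1$ and $3$ of $Q$ are
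perpendicular. Therefore $\chi_\fp(r_1)=-1$ and $\chi_\fp(r_4r_1r_4)=1$. In the same way,
$r'_3$ commutes with $r'_4$, so $\chi_\fq(r'_3)=-1$ and $\chi_\fq(r'_2r'_3r'_2)=1$.
Altogether we obtain
\[
\begin{array}{c|ccccc}
P&6a&3a&c&3b&d\\ \hline
\chi_\fp&-1&1&-\theta_\fp&1&-\theta_\fp\\
\chi_\fq&-1&-1&1&\theta_\fq&\theta_\fq
\end{array}
\qquad\qquad
\begin{array}{c|ccccc}
P'&2c&c&d&3a&3b\\ \hline
\chi_\fp&\theta_\fp&\theta_\fp&\theta_\fp&1&-1\\
\chi_\fq&-1&1&-\theta_\fq&1&-\theta_\fq
\end{array}
\]
Multiplying each column by $\theta_\infty$, and using (\ref{eq:signs}) and
(\ref{eq:theta}), gives the signs in (\ref{eq:tables}).
\end{proof}

\section{Trace formulae}
\label{sec4}

In order to treat closed surfaces at the same time, we allow an auxiliary level
$\fl$, which is either $\fo$ or an odd prime ideal. In the second case we replace
$K_\fl$ and $K'_\fl$ by the images of the unit groups of local Eichler orders of level
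$\fl$. In this section $K$ and $K'$ denote the resulting groups, and
\[
\Gamma_\fl=G(F)\cap K,\qquad\Gamma'_\fl=G'(F)\cap K' .
\]

The preimage of $K_w$ in $B_w^\times$ has all units of $\fo_w$ among its reduced norms,
and $F$ has narrow class number one. The norm theorem and strong approximation
\cite[Ch.~III, \S4]{Vig1} therefore give
\begin{equation}
\label{eq:approx}
G(\A)=G(F)\;G(F\otimes\R)^\circ\,K ,
\end{equation}
where ${}^\circ$ denotes the identity component. The same holds for $G'$. In
particular, $\Gamma_\fl$ and $\Gamma'_\fl$ contain orientation reversing elements, and for
prime $\fl$ they have index $|\fo/\fl|+1$ in $\Gamma$ and $\Gamma'$. So in all cases they
have the same covolume, which we call $V_\fl$.

We give volume one to each $K_w$ and to $G(F_{\infty_2})\cong SO(3)$. On $PGL_2(\R)$ we
use the measure that induces the hyperbolic area and gives volume one to the
stabiliser $PO(2)$ of a point $z_0\in\cH$. Let $h$ be an even function whose Fourier
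transform is smooth and compactly supported, and let $\Phi$ be the point-pair
invariant with Selberg transform $h$, see \cite{Sel}. We define $f=\prod_wf_w$ on
$G(\A)$ by
\[
f_{\infty_1}(g)=\chi_\infty(g)\,\Phi(gz_0,z_0),\qquad f_{\infty_2}=1,\qquad
f_\fp=f_{\theta_\fp},\qquad f_\fq=f_{\theta_\fq},
\]
and by taking the characteristic function of $K_w$ at every odd prime.

An element $\gamma\ne1$ of $G(F)$ generates a quadratic field $E_\gamma\subset B$. Let
$T_\gamma$ be the torus $E_\gamma^\times/F^\times$, with a product measure on its adelic
points, and put
\[
I_w(\gamma)=\int_{T_\gamma(F_w)\backslash G(F_w)}f_w(g^{-1}\gamma g)\,dg .
\]
We set $\iota(\gamma)=2$ if $\gamma$ has trace zero, and $\iota(\gamma)=1$ otherwise.

\begin{prop}
\label{prop:trace}
Let $\frac14+\rho_n^2$ run through the eigenvalues of the Laplacian on
$L^2(\Gamma_\fl,\chi)$, with multiplicities. Then
\begin{equation}
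\label{eq:trace}
\sum_nh(\rho_n)=V_\fl\,\Phi(z_0,z_0)+\sum_{\{\gamma\}\ne\{1\}}
\frac{\vol\bigl(T_\gamma(F)\backslash T_\gamma(\A)\bigr)}{\iota(\gamma)}
\prod_wI_w(\gamma),
\end{equation}
where the last sum is over conjugacy classes in $G(F)$ and has finitely many
non-zero terms. The corresponding formula holds for $G'$ and
$L^2(\Gamma'_\fl,\chi')$.
\end{prop}

\begin{proof}
As $B$ is a division algebra, $G(F)\backslash G(\A)$ is compact. Consider the
functions $\varphi$ in $L^2(G(F)\backslash G(\A))$ that transform on the right under
$PO(2)\times SO(3)\times K$ by the character $\chi_\infty\chi_\fp\chi_\fq$. Right
convolution with $f$ preserves this subspace and annihilates its orthogonal
complement. By (\ref{eq:approx}), the rule
\[
\psi(gz_0)=\chi_\infty(g)\,\varphi(g),\qquad g\in G(F_{\infty_1}),
\]
identifies the subspace with $L^2(\Gamma_\fl,\chi)$. Convolution with $f$ becomes the
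integral operator with kernel $\Phi$, whose trace is the left-hand side of
(\ref{eq:trace}).

By the trace formula for a compact quotient, see e.g.\ \cite[\S9]{Gel}, this trace is
also equal to
\[
\sum_{\{\gamma\}}\int_{Z(\gamma)\backslash G(\A)}f(g^{-1}\gamma g)\,dg ,
\]
where $Z(\gamma)$ is the centraliser of $\gamma$ in $G(F)$. The identity contributes
$V_\fl\,\Phi(z_0,z_0)$. For $\gamma\neq1$, a relation $g\gamma g^{-1}=\lambda\gamma$ in
$B^\times$ with $\lambda\in F^\times$ forces $\lambda=\pm1$. By the Skolem--Noether
theorem, $\lambda=-1$ occurs exactly when $\tr\gamma=0$. Hence $T_\gamma(F)$ has index
$\iota(\gamma)$ in $Z(\gamma)$, and the formula follows.
\end{proof}

\begin{theorem}
\label{thm:compare}
For every $\fl$ and every choice of signs satisfying {\rm(\ref{eq:signs})}, the
Laplacians on $L^2(\Gamma_\fl,\chi)$ and $L^2(\Gamma'_\fl,\chi')$ have the same
eigenvalues with the same multiplicities.
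\end{theorem}

\begin{proof}
We compare the right-hand sides of the two formulae in
Proposition~\ref{prop:trace}. The identity terms agree.

By the Skolem--Noether theorem, the non-trivial conjugacy classes of $G(F)$
correspond to the irreducible polynomials $X^2-tX+n$ over $F$ whose splitting field
$E$ embeds in $B$, modulo the scaling $(t,n)\mapsto(\lambda t,\lambda^2n)$. By
(\ref{eq:ram}), the embedding condition says that $E$ is non-split at $\infty_2$ and at
$\fp$. If $E$ splits at $\fq$, then $I_\fq(\gamma)=0$ by Lemma~\ref{lem:local}(ii). So only
the polynomials for which $E$ is non-split at all three places $\infty_2,\fp,\fq$
contribute. Interchanging $\fp$ and $\fq$, we see that the contributions for $G'$ are
indexed by the same set.

Fix such a polynomial, and let $\gamma$ and $\gamma'$ be corresponding elements. We
identify their tori and use the same measures on both. The factors in front of the
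products in (\ref{eq:trace}) then agree. For $w\ne\fp,\fq$ there is an isomorphism
$B_w\cong B'_w$ that matches the test functions and the measures. It carries $\gamma$
to a conjugate of $\gamma'$, so $I_w(\gamma)=I_w(\gamma')$.

At $\fp$ and $\fq$ the torus is compact, and the orbital integral is the sum $S_A$ of
Lemma~\ref{lem:local} divided by the volume of the torus. At each of these two places,
one of the algebras is $M$ and the other is $D$. By Lemma~\ref{lem:local}(i),
\[
I_\fp(\gamma)=-I_\fp(\gamma'),\qquad I_\fq(\gamma)=-I_\fq(\gamma').
\]
The two signs cancel, and so the two right-hand sides are equal term by term.

Hence the sums $\sum_nh(\rho_n)$ agree for all admissible $h$. By Weyl's law we may
pass to the limit $h(\rho)=e^{-s(\rho^2+1/4)}$, $s>0$, by cutting off the Fourier
transform. Thus the heat traces coincide, and they determine the spectra.
\end{proof}

\section{Main theorems}
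\label{sec5}

\begin{theorem}
\label{thm:iso}
For each of the eight choices of signs with $\sigma_1\sigma_2\sigma_3\sigma_4=1$, the
pentagons $P$ and $P'$, with the boundary conditions {\rm(\ref{eq:tables})}, have the same
Laplace eigenvalues with the same multiplicities.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:Gamma} and the discussion in Section~\ref{sec2}, the two boundary
problems are equivalent to the eigenvalue problems on $L^2(\Gamma,\chi)$ and
$L^2(\Gamma',\chi')$. Now apply Theorem~\ref{thm:compare} with $\fl=\fo$.
\end{proof}

If all $\sigma_m$ are $-1$, the Neumann condition is imposed on the side of length $3a$
of $P$ and on the side of length $c$ of $P'$, and the Dirichlet condition everywhere
else. If all $\sigma_m$ are $+1$, the two conditions are interchanged.

\begin{theorem}
\label{thm:inc}
The pentagons $P$ and $P'$ are incommensurable. More precisely, each of them has
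infinitely many periodic billiard trajectories, with pairwise irrational length
ratios, such that no rational multiple of any of these lengths is the length of a
periodic trajectory in the other.
\end{theorem}

\begin{proof}
Let $\gamma$ be an element of $\Gamma$ or $\Gamma'$ with translation length $\ell>0$, and
let $\eta\in\R$ be the ratio of its eigenvalues at $\infty_1$. Then $|\eta|=e^{\pm\ell}$,
and $\eta$ is an element of relative norm one in a quadratic extension isomorphic to
$E_\gamma$. If $\eta^m\in F$, then $\eta^{2m}=1$, and so $m=0$. Hence
\[
E_\gamma\cong F(e^{2m\ell})\qquad\text{for all integers }m\ge1 .
\]
Two elements whose lengths have a rational ratio therefore generate isomorphic
extensions of $F$.

By weak approximation there are infinitely many quadratic extensions $E/F$ that are
split at $\infty_1$ and $\fq$ and non-split at $\infty_2$ and $\fp$. By (\ref{eq:ram}),
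such a field embeds in $B$ but not in $B'$. Its unit group has rank two, while that of
$F$ has rank one. So $E$ contains a unit that has infinite order in $G(F)$. This unit
lies in a compact subgroup of the finite adelic points of $G$, and so a power of it
lies in $G(F)\cap K=\Gamma$. This power is of infinite order in a cocompact discrete
group, so it has positive translation length. By the first paragraph, no rational
multiple of this length occurs in $\Gamma'$, and different fields $E$ give lengths with
irrational ratio.

The same argument applies with $\fp$ and $\fq$ interchanged. Since commensurable groups
have the same translation lengths up to rational multiples, $\Gamma$ and $\Gamma'$ are
incommensurable.
\end{proof}

We say that a polygon is \emph{assembled from} a polygon $Y$ if it is the union of
finitely many copies of $Y$ with disjoint interiors, such that each side of each copy
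either lies in the boundary or is shared with the mirror image of that copy in that
side. The transplantation method requires both drums to be assembled from one tile.

\begin{cor}
\label{cor:tile}
There is no polygon from which both $P$ and $P'$ can be assembled. In particular,
Theorem~{\rm\ref{thm:iso}} cannot be obtained by transplantation.
\end{cor}

\begin{proof}
Suppose that $P$ is assembled from $Y$, where $Y$ is one of the copies, and let $W_Y$
be the group generated by the reflections in the sides of $Y$. The $\Gamma$-images of
the copies form a locally finite tiling of $\cH$, in which the mirror image of any tile
in any of its sides is again a tile. Hence the tiles are exactly the $W_Y$-images of
$Y$, and $W_Y$ is discrete. Every side of $P$ contains a side of a tile, so
$\Gamma\subset W_Y$, and the index is finite because $\Gamma$ is cocompact. If $P'$ were
assembled from $Y$ as well, a conjugate of $\Gamma'$ would also have finite index in
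$W_Y$. This contradicts Theorem~\ref{thm:inc}.
\end{proof}

\begin{theorem}
\label{thm:closed}
For infinitely many $g$ there are two incommensurable closed orientable hyperbolic
surfaces of genus $g$ that carry flat real line bundles, with holonomy in $\{\pm1\}$,
whose Laplacians have the same spectrum.
\end{theorem}

\begin{proof}
The totally positive numbers $\omega+2$ and $3-\omega$ generate $\fp$ and $\fq$, and their
product is $2$. By Chebotarev's theorem there are infinitely many odd primes $\fl$
modulo which both are squares while $-1$ is not. For such a prime, let $\Gamma_\fl^+$ be
the orientation preserving subgroup of $\Gamma_\fl$. It has index two.

We claim that $\Gamma_\fl^+$ is torsion free. The rotations in $\Gamma$ have order $2$ or
$4$, so it suffices to exclude involutions. An involution is represented by a pure
quaternion $x$ whose norm is totally positive and has even valuation at all odd
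primes. After scaling, $-x^2$ is one of $1$, $\omega+2$, $3-\omega$, $2$. Thus $x^2$ is not
a square modulo $\fl$. But an element of $K_\fl$ is triangular modulo $\fl$, so that $x^2$
would have to be a square. The claim follows, and it holds in the same way for the
orientation preserving subgroup of $\Gamma'_\fl$.

The quotients of $\cH$ by these two groups are closed surfaces of genus
$1+\frac38(|\fo/\fl|+1)$. They are incommensurable by Theorem~\ref{thm:inc}. On each of
them, $\chi_\fp\chi_\fq$ defines a flat real line bundle. Its space of sections is the sum
of the two spaces $L^2(\Gamma_\fl,\chi)$, respectively $L^2(\Gamma'_\fl,\chi')$, that belong
to $\theta_\infty=1$ and $\theta_\infty=-1$, with $\theta_\fp$ and $\theta_\fq$ fixed. Since
(\ref{eq:theta}) allows all eight triples of signs, Theorem~\ref{thm:compare} applies
to both summands.
\end{proof}

We close with a remark on the boundary conditions. The perimeters of $P$ and $P'$ are
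different, about $7.43$ and $7.18$, so the pentagons are not isospectral for pure
Dirichlet or pure Neumann conditions. With the conditions (\ref{eq:tables}), the Neumann
length minus the Dirichlet length is $3a\sigma_1+3b\sigma_2+c\sigma_3+d\sigma_4$ for both,
as equality of the heat traces requires. The signs are also what makes the split
orbital integrals in Lemma~\ref{lem:local} vanish. This is how the trajectories of
Theorem~\ref{thm:inc} drop out of the trace formula, and why the conclusion of Reid's
theorem \cite{Reid1} fails for these arithmetic drums.

\end{document}
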